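\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\calA{\mathcal{A}}\def\calB{\mathcal{B}}\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}\def\calG{\mathcal{G}}\def\calK{\mathcal{K}}
\def\calL{\mathcal{L}}\def\calO{\mathcal{O}}\def\calP{\mathcal{P}}
\def\calS{\mathcal{S}}\def\calV{\mathcal{V}}
\def\frb{\mathfrak{b}}\def\frg{\mathfrak{g}}\def\frn{\mathfrak{n}}\def\frt{\mathfrak{t}}
\def\bbA{\mathbb{A}}\def\bbC{\mathbb{C}}\def\bbD{\mathbb{D}}
\def\bbP{\mathbb{P}}\def\bbQ{\mathbb{Q}}\def\bbZ{\mathbb{Z}}
\def\bG{\mathbf{G}}\def\bB{\mathbf{B}}\def\bN{\mathbf{N}}\def\bT{\mathbf{T}}
\def\sD{\mathsf{D}}\def\sP{\mathsf{P}}
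\def\ox{\otimes}\def\Lox{\otimes^{\mathbb{L}}}\def\isom{\cong}
\def\aisom{\xrightarrow{\sim}}\def\bs{\backslash}
\def\dR{\mathrm{dR}}\def\la{\mathrm{la}}\def\sm{\mathrm{sm}}\def\perf{\mathrm{perf}}
\def\Gr{\mathrm{Gr}}\def\Bun{\mathrm{Bun}}\def\IC{\mathrm{IC}}
\def\BC{\mathrm{BC}}\def\BL{\mathrm{BL}}\def\Log{\mathcal{L}og}
\def\LG{\mathrm{L}\mathbf{G}}\def\LpG{\mathrm{L}^+\mathbf{G}}
\def\hat{\widehat}\def\tilde{\widetilde}\def\bar{\overline}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\HH}{HH}

\begin{document}
\title{Quantum groups and locally analytic $\text{Ext}^1$-groups\\ for split $p$-adic groups}
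\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
Let $G$ be a split semisimple group over a finite extension of $\bbQ_p$. To a smooth irreducible representation with supercuspidal $L$-parameter $\varphi$ we attach an exact faithful functor from Iwahori-constructible perverse sheaves on the affine Grassmannian to duals of admissible locally analytic representations of $G$. The source is a form of the principal block of a quantum group at a root of unity. We compute the Lie algebra cohomology of every module in the image. As an application, we realize $r_\mu\circ\varphi$ in locally analytic $\Ext^1$-groups and construct the universal extensions, for minuscule and non-minuscule cocharacters $\mu$ alike. For $\PGL_2$, the simplest of these extensions is the de Rham complex of the Drinfeld tower.

\tableofcontents

\section{Introduction}
Let $L$ be a finite extension of $\bbQ_p$. A de Rham representation of $\Gal(\bar L/L)$ is described by a Weil-Deligne representation $W$ and a Hodge filtration. The classical local Langlands correspondence turns $W$ into a smooth representation $\pi$ and forgets the filtration. In the $p$-adic local Langlands program, the filtration should reappear in the way $\pi$ extends to a larger locally analytic representation. For $\GL_m(L)$, Breuil \cite{Bre19} conjectures that there are admissible locally analytic representations $\Pi^j$, independent of the filtration, with $\Ext^1(\Pi^j,\pi)\isom\bigwedge^jW$. The line cut out by the filtration should give the extension that occurs in completed cohomology.

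When $W$ is irreducible, the first difficulty is to find any candidate for $\Pi^j$. For $\GL_2$ it is provided by the Drinfeld tower. The $\Ext^1$-group was computed by Ding \cite{Din22} for $L=\bbQ_p$ and by Su \cite{Su25} for all $L$, and admissibility was obtained by global methods \cite{DLB17,QS}. In higher rank, the computations in \cite{Bre19,BQ24,Qia25,LSW26} start from parabolic induction or from the Drinfeld space without level, and so do not reach supercuspidal parameters. Local Shimura varieties give further locally analytic representations \cite{DRC24}, but they exist only for minuscule cocharacters. This misses one of the two fundamental coweights of $\mathrm{PGSp}_4$, and all those of $G_2$, $F_4$ and $E_8$. For a non-minuscule cocharacter the moduli space of local shtukas is only a diamond, and has no de Rham complex.

Let $\bG$ be a split semisimple group over $L$ with dual group $\check G$, and put $G=\bG(L)$. Let $E$ be a large finite extension of $\breve L$, and let $D(G)$ be the algebra of $E$-valued locally $L$-analytic distributions on $G$. Coadmissible $D(G)$-modules are the strong duals of admissible locally analytic representations \cite{ST03}. For an admissible smooth representation $\pi$, we write $\hat\pi$ for the strong dual of the contragredient $\pi^\vee$. We consider the following objects.
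\begin{itemize}
\item Let $b\in B(\bG)$ be basic, and let $\tau$ be an irreducible smooth representation of the inner form $G_b$. We assume that its Fargues-Scholze parameter $\varphi$ \cite{FS21} is \emph{supercuspidal}, that is, it factors through no proper parabolic subgroup of $\check G$. For example, $\tau$ may be any supercuspidal representation of $\PGL_m(L)$. Let $S_\varphi$ be the centralizer of $\varphi$, a finite group.
\item Let $\Gr$ be the $B_{\dR}^+$-affine Grassmannian. Let $\sP_b$ be the category of perverse sheaves with de Rham coefficients which are constant along Iwahori orbits and are supported on the component of $\Gr$ attached to $b$. After extension of scalars, $\sP_b$ is the principal block of Lusztig's quantum group for $\check G$ at a root of unity (Corollary \ref{cor:quantum}).
\item For a dominant cocharacter $\lambda$, let $\calS_\lambda$ be the Satake sheaf and $r_\lambda$ the corresponding irreducible representation of $\check G$. Let $T_\lambda\tau$ be the $\tau$-part of the intersection cohomology of the moduli space of local shtukas of type $(b,\lambda)$. It is a complex of smooth representations of $G$.
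\end{itemize}
The results of \cite{Su25} suggest two questions.
\begin{itemize}
\item Is there a canonical supply of admissible locally analytic representations of $G$ attached to $\tau$?
\item Do their extensions with smooth representations realize $r_\mu\circ\varphi$ for all $\mu$?
\end{itemize}
Our main result answers the first question. Let $\frg$ be the Lie algebra of $\bG$ over $E$, and let $\Av$ be the functor of averaging over the positive loop group, defined in (\ref{eq:Av}).

\begin{theorem}\label{thm:introA}
There is an $E$-linear functor $M_\tau$ from $\sP_b$ to the category of coadmissible $D(G)$-modules with the following properties.
\begin{enumerate}[(i)]
\item (Theorem \ref{thm:main}, Corollary \ref{cor:faithful}) The functor $M_\tau$ is exact and faithful.
\item (Theorem \ref{thm:main}) Every $M_\tau(\calP)$ has generalized trivial infinitesimal character, and its Beilinson-Bernstein localizations are holonomic.
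\item (Corollary \ref{cor:smooth}) The complex $T_\lambda\tau$ lies in degree $0$, and $M_\tau(\calS_\lambda)\isom\hat{T_\lambda\tau}$.
\item (Theorem \ref{thm:Lie}) For all $\calP$ and $i$, we have $H^i(\frg,M_\tau(\calP))\isom M_\tau({}^pH^i\Av\calP)$.
\end{enumerate}
\end{theorem}

Thus every exact sequence in this block of the quantum group gives an exact sequence of admissible representations of $G$. To answer the second question, we apply $M_\tau$ to a Weyl module and its simple quotient. Let $\mu\neq0$ be a dominant cocharacter in the component attached to $b$. If $\mu$ is supported on a single simple factor of type $A_1$, assume that it is minuscule. The standard sheaf of the open Iwahori orbit in the support of $\calS_\mu$ surjects onto $\calS_\mu$, and we obtain an exact sequence of coadmissible modules
\begin{align}\label{eq:introseq}
0\to M_{c,\mu}\to\tilde M_\mu\to\hat{T_\mu\tau}\to0.
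\end{align}

\begin{theorem}[Theorem \ref{thm:Ext1}, Corollary \ref{cor:param}]\label{thm:introB}
Let $\pi$ be an admissible smooth representation of $G$. The extension (\ref{eq:introseq}) is universal, and there are isomorphisms
\begin{align*}
\Ext^1_{D(G)}(\hat\pi,M_{c,\mu})\isom\Hom_G(\pi,T_\mu\tau)\isom\Hom_{S_\varphi}(\delta_{\pi,\tau},r_\mu\circ\varphi),
\end{align*}
where $\delta_{\pi,\tau}$ is a finite-dimensional representation of $S_\varphi$ independent of $\mu$. If $\bG=\PGL_m$ and $\pi$ is the Jacquet-Langlands transfer of $\tau$, this space is isomorphic to $r_\mu\circ\varphi$.
\end{theorem}

For $\PGL_2$ and minuscule $\mu$, the sequence (\ref{eq:introseq}) is the one studied in \cite{Su25}; see Remark \ref{rmk:PGL2}.

\begin{remark}
Theorem \ref{thm:introB} gives the local $\Ext^1$-isomorphism in Breuil's conjecture and its analogue for other groups. It does not give the whole conjecture. We do not prove that our modules have finite length, that $M_\tau$ is full or preserves simplicity, or that the extensions occur in completed cohomology.
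\end{remark}

To construct $M_\tau(\calP)$, we convolve $\calP$ with the sheaf on $\Bun_\bG$ defined by $\tau$. We use sheaves on analytic de Rham stacks \cite{ABLRS25}, which make sense on diamonds. The result is a $G$-equivariant analytic $D$-module on the flag variety, and we complete its global sections. The main work is to show that this complex lies in degree $0$. There are three steps.
\begin{enumerate}[(i)]
\item Over an Iwahori orbit, the space of shtukas is controlled by a complete intersection in a perfectoid polydisc. A Lefschetz-type argument then bounds its cohomology from below.
\item Two facts about quantum groups extend this bound to all perverse sheaves: injective modules have Weyl filtrations, and simple modules satisfy the Steinberg tensor product theorem.
\item Twisting by the exponential of a generic quadratic function is an exact test on modules over affinoid Weyl algebras. It shows that our complexes are holonomic, and duality then gives the opposite bound.
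\end{enumerate}
Several ideas are borrowed. The relation between Hecke eigen-objects on the affine Grassmannian and the small quantum group is from \cite{ABBGM05}. The degeneration in Proposition \ref{prop:compare} adapts a construction of Bando \cite{Ban23}. The use of suave objects to prove admissibility follows the smooth case in \cite{FS21,HM24}. Step (iii) is modelled on the generic vanishing theorem of Katz-Laumon \cite{KL85}. The facts we need about Hecke operators come from \cite{FS21,Sch25a} and the realization functor of \cite{Aok26}.

\subsubsection*{Notations and conventions}
Let $\breve L$ be the completed maximal unramified extension of $L$. We enlarge $E$ by a finite extension whenever needed. Let $\varpi$ be a uniformizer of $E$, let $k$ be its residue field, which is algebraically closed, and let $C$ be a completed algebraic closure of $E$.

We fix a split model of $\bG$ over $\calO_L$ and a Borel subgroup $\bB=\bT\bN$. The Lie algebras over $E$ are $\frg,\frb,\frt,\frn$. Put $d=\dim\bN$, $r=\dim\bT$ and $n=2d+r$. Let $X=\bG/\bB$ and $\tilde X=\bG/\bN$, viewed as rigid spaces over $E$. Topological vector spaces are regarded as solid vector spaces, and complexes of locally analytic representations are taken in the sense of \cite{RJRC23}. The groups $\Ext_{D(G)}$ are those of abstract modules.

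\section{Locally analytic representations from perverse sheaves}
In this section we construct $M_\tau$ and prove that it is exact with coadmissible values. The first four subsections are geometric. The last two pass from sheaves to distribution modules.

\subsection{Sheaves on analytic de Rham stacks}
All spaces are regarded as quasi-finite dimensional arc-stacks over $E$, or over an extension of $E$, as in \cite{ABLRS25}. For such a stack $Y$, let $\Sh(Y)$ be the category of solid quasi-coherent sheaves on its analytic de Rham stack $Y^{\dR}$, formed relative to the base field. We use the following results. The first two are from \cite{ABLRS25}.
\begin{enumerate}[(S1)]
\item The categories $\Sh(Y)$ form a six-functor formalism with arc-descent and excision. The functor $Y\mapsto Y^{\dR}$ commutes with limits, and the cohomology of an inverse limit of affinoids is the direct limit of their cohomologies. Smooth maps of relative dimension $e$ are cohomologically smooth with dualizing complex $1[2e]$, and proper maps are cohomologically proper. Pullback along an $\bbA^1$-bundle is fully faithful. For a locally profinite group $H$, the objects of $\Sh([*/H])$ are complexes of solid smooth representations.
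\item If $Y$ is a smooth partially proper rigid space, then $Y^{\dR}$ is the quotient of $Y$ by the overconvergent neighbourhood of the diagonal. So $\calF\in\Sh(Y)$ has an underlying $\calO_Y$-module $\calF_\calO$. For a vector bundle with integrable connection, $R\Gamma$ and $R\Gamma_c$ are computed by the de Rham complex. On an affinoid subdomain one obtains overconvergent sections and overconvergent de Rham cohomology.
\item There is a realization functor from Berkovich motives on $Y$ to $\Sh(Y)$, commuting with $\ox$, $f^*$ and $f_!$. It is the Hyodo-Kato realization \cite[Theorem D and \S1.3]{Aok26} followed by restriction to the untilt. See also \cite[Remark 2.1]{Sch25a} and \cite[Appendix to Lecture XI]{Sch25b}.
\end{enumerate}

We also use the notion of a \emph{suave}, or universally locally acyclic, object \cite[\S4.4--4.5]{HM24}. If $\calF$ is suave for $f:Y\to S$, with Verdier dual $\mathrm D\calF$, then $\mathrm D\mathrm D\calF\isom\calF$ and
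\begin{align}\label{eq:suave}
\mathrm D\calF\ox f^*W\isom R\underline{\Hom}(\calF,f^!W)\qquad\text{for every sheaf }W\text{ on }S.
\end{align}
Suave objects and their duals are compatible with base change, with morphisms of six-functor formalisms, with pullback along cohomologically smooth maps, and with proper pushforward. If $\calF$ is suave over $S$ and $\calG$ is suave on $S$, then $\calF\ox f^*\calG$ is suave, and its dual is the tensor product of the duals.

\subsection{Perverse sheaves on the affine Grassmannian}
Let $\Gr=\LG/\LpG$, where $\LpG(R)=\bG(B_{\dR}^+(R))$ and $\LG(R)=\bG(B_{\dR}(R))$. Let $I$ and $I^+$ be the preimages of $\bB$ and $\bN$ in $\LpG$. We only consider sheaves with bounded support, on which these groups act through finite-dimensional quotients.

Each $I$-orbit $j_w:\Gr_w\to\Gr$ is an iterated $\bbA^1$-bundle, of dimension $\ell(w)$. Put
\[
\Delta_w=j_{w!}1[\ell(w)],\qquad\nabla_w=j_{w*}1[\ell(w)],
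\]
and let $\sD\subset\Sh(\Gr)$ be the triangulated subcategory generated by the $\Delta_w$. The usual induction along Bott-Samelson resolutions uses only (S1). It shows that $\Delta_w$ is suave with dual $\nabla_w$, and that the $\nabla_w$ also generate $\sD$. By adjunction,
\begin{align}\label{eq:orth}
R\Hom(\Delta_w,\nabla_w)=E,\qquad R\Hom(\Delta_v,\nabla_w)=0\quad(v\neq w).
\end{align}
Gluing gives the perverse $t$-structure on $\sD$. Its heart $\sP$ is a finite length category with simple objects $\IC_w$. The same constructions apply to the affine flag variety and to equivariant sheaves.

For a dominant cocharacter $\lambda$, let $\lambda^+$ and $\lambda^-$ be the open and the closed $I$-orbit in the $\LpG$-orbit of $\lambda$. Put $\calS_\lambda=\IC_{\lambda^+}$ and $d_\lambda=\ell(\lambda^+)-\ell(\lambda^-)$. Then $d_\lambda$ is the dimension of the partial flag variety attached to $\lambda$.

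As $I^+$ is an iterated extension of affine lines, every $\calP\in\sD$ is canonically $I^+$-equivariant. We have $\tilde X=\LpG/I^+$. Let $\tilde\calP$ be the pullback of $\calP$ along
\[
\tilde X\times\Gr\to[I^+\bs\Gr],\qquad(g,y)\mapsto g^{-1}y.
\]
It is $\LpG$-equivariant, and it descends to $X\times\Gr$ if $\calP$ is $I$-equivariant. Define the $\LpG$-equivariant complex
\begin{align}\label{eq:Av}
\Av\calP=\pr_{2!}\tilde\calP[r].
\end{align}
Both $\Av$ and the convolution functors $\calP\mapsto\calP*\calS_\lambda$ preserve $\sD$.

\begin{proposition}\label{prop:compare}
Fix an isomorphism $C\isom\bbC$. After extension of scalars to $C$, the category $\sD$ is equivalent to the category of Iwahori-constructible complexes on the complex affine Grassmannian of $\bG$. The equivalence preserves $\Delta_w$, $\nabla_w$ and the $t$-structures, and it commutes with $\Av$ and with convolution by $\calS_\lambda$.
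\begin{proof}
We connect the two categories by a chain of functors, each of which is a base change or a morphism of six-functor formalisms. Such a functor commutes with $\Av$ and convolution. It preserves $\Delta_w$, hence also the dual object $\nabla_w$. Both families generate, so by (\ref{eq:orth}) the functor is a $t$-exact equivalence provided that the bases have the same cohomology. In the same way, base change from $E$ to $C$ is extension of scalars.

Over $C$, choose a generator $\xi$ of the kernel of $B_{\dR}^+\to C$. On the closed perfectoid unit disc, with tilted coordinate $z$, consider the sheaf of rings
\[
R\mapsto B_{\dR}^+(R)[[u]]/(\xi-[z]u).
\]
It is $u$-adically complete and $u$-torsion free, with quotient $R$ modulo $u$. It therefore defines a family of affine Grassmannians over the disc, with Bott-Samelson resolutions and Iwahori orbits as above. The disc has trivial cohomology. The fibre at $z=1$ is $\Gr$, and the fibre at $z=0$ is the analytification of the algebraic affine Grassmannian. So the categories attached to these two fibres are equivalent.

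On algebraic varieties over $C$, both $Y\mapsto\Sh(Y^{\mathrm{an}})$ and complex sheaves on $Y(\bbC)$ receive a realization functor from motives \cite{DG22}. By the comparison theorems of Kiehl and Grothendieck, the motivic ring spectrum attached to either realization is algebraic de Rham cohomology. Both realizations therefore factor through the six-functor formalism of modules over this spectrum. This gives the last two functors of the chain.
\end{proof}
\end{proposition}

\begin{corollary}\label{cor:quantum}
After extension of scalars to $C$, the following statements hold.
\begin{enumerate}[(i)]
\item The part of $\sP$ supported on any one component of $\Gr$ is equivalent to the principal block of finite-dimensional modules over Lusztig's quantum group for $\check G$, at a root of unity of large prime order. The $\Delta_w$ correspond to Weyl modules.
\item Every object of $\sP$ embeds in a successive extension of objects $\Delta_w$.
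\item There is a finite set $\mathcal R$ of orbits such that every simple object is a direct summand of some $\IC_w*\calS_\lambda$ with $w\in\mathcal R$.
\end{enumerate}
\begin{proof}
Each component is isomorphic, with its stratification, to the affine Grassmannian of the simply connected cover of $\bG$. So (i) is the theorem of \cite{ABG04}. The block has enough injectives, and these are projective and have Weyl filtrations \cite{APW91}. This gives (ii).

For adjoint $\bG$, the Steinberg tensor product theorem \cite{ABBGM05} says that every simple object is $\IC_w*\calS_\lambda$ with $w$ restricted, and there are finitely many restricted $w$. For general $\bG$, the dominant coweights are a finite union of translates of the dominant cocharacters. As $\calS_{\nu+\lambda}$ is a summand of $\calS_\nu*\calS_\lambda$, part (iii) follows.
\end{proof}
\end{corollary}

\subsection{Convolution with a supercuspidal representation}
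Let $\Bun_\bG$ be the stack of $\bG$-bundles on the Fargues-Fontaine curve of $L$, base changed to $E$. Modifying the trivial bundle gives the Beauville-Laszlo map $\BL:[G\bs\Gr]\to\Bun_\bG$, which is bijective on connected components. Let $\sP_b\subset\sP$ be the part supported on the component attached to $b$.

For a basic element $b'$ and a smooth representation $\sigma$ of $G_{b'}$, let $\calA_\sigma$ be the extension by zero of $\sigma$ from the open stratum $[*/G_{b'}]$. For $\calP\in\sD$ and $\calA\in\Sh(\Bun_\bG)$, define
\[
\calP\star\calA=\pr_{1!}(\tilde\calP\ox\pr_2^*\BL^*\calA)\in\Sh([G\bs\tilde X]).
\]
We abbreviate $\calP\star\calA_\sigma$ to $\calP\star\sigma$. If $\calP$ is $I$-equivariant, we regard $\calP\star\calA$ as a sheaf on $[G\bs X]$.

Let $T_\lambda$ be the Hecke operator with kernel $\calS_\lambda$, and let $r_\lambda$ be the corresponding representation of $\check G$. The fibre of $T_\lambda\calA_\tau$ at the trivial bundle is
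\[
T_\lambda\tau=R\Gamma_c(\Gr,\calS_\lambda\ox\BL^*\calA_\tau).
\]
By base change, $\calS_\lambda\star\tau$ is the constant sheaf with fibre $T_\lambda\tau$, and
\begin{align}\label{eq:assoc}
(\calP*\calS_\lambda)\star\calA\isom\calP\star T_\lambda\calA.
\end{align}
The parameter of $\tau^\vee$ is the twist of $\varphi$ by the Chevalley involution \cite[\S IX.5]{FS21}. So everything we prove for $\tau$ also holds for $\tau^\vee$.

\begin{proposition}\label{prop:FS}
\begin{enumerate}[(i)]
\item The sheaf $\calA_\tau$ is suave, with dual $\calA_{\tau^\vee}$.
\item For each irreducible representation $\delta$ of $S_\varphi$ there is a sheaf $\calB_\delta$ such that, for all $\lambda$,
\begin{align}\label{eq:spectral}
T_\lambda\calA_\tau\isom\bigoplus_\delta\calB_\delta\ox\Hom_{S_\varphi}(\delta,r_\lambda\circ\varphi).
\end{align}
Each $\calB_\delta$ is a finite direct sum of shifts of sheaves $\calA_\sigma$ with $\sigma$ irreducible and supercuspidal.
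\end{enumerate}
\begin{proof}
We run the argument of \cite[\S X.2]{FS21} with motives and then apply (S3). Tate twists become trivial after realization, so we omit them. The motivic Satake sheaves are self-dual with mixed Tate stalks. Their support conditions can therefore be read off $\ell$-adically, and they realize to the $\calS_\lambda$.

By \cite[Theorem 6.2]{Sch25a}, perfect complexes on the stack of $L$-parameters act on compact motives on $\Bun_\bG$, extending the Hecke action. The parameter $\varphi$ defines an open and closed substack $[*/S_\varphi]$, hence an idempotent $e$ in the center of the category of motives. On each stratum $e$ acts through an idempotent of the Bernstein center, which agrees with its $\ell$-adic version. By compatibility with parabolic induction \cite[\S IX.7]{FS21}, it vanishes on non-basic strata and on non-supercuspidal Bernstein components.

It follows that a motive on which $e=1$ is both the $!$-extension and the $*$-extension of its restriction to the basic strata. As $\tau$ is admissible and supercuspidal, the motive $\calA_\tau$ is suave and compact \cite[Theorem 3.1]{Sch25a}. Its dual is the $*$-extension of $\tau^\vee$, which is $\calA_{\tau^\vee}$. This proves (i).

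Let $\calB_\delta$ be the result of acting on $\calA_\tau$ by the vector bundle $\delta$ on $[*/S_\varphi]$. Decomposing $r_\lambda|_{S_\varphi}$ gives (\ref{eq:spectral}). The motive $\calB_\delta$ is compact and $e=1$ on it. Supercuspidal representations of semisimple groups split off, so $\calB_\delta$ is a finite sum of objects $\calA_\sigma\ox N_\sigma$, where the $N_\sigma$ are dualizable motives over $k$. These realize to perfect complexes of $E$-vector spaces.
\end{proof}
\end{proposition}

\begin{corollary}\label{cor:dual}
The sheaf $\IC_w\star\tau$ on $[G\bs X]$ is suave, with dual $(\IC_w\star\tau^\vee)[2d]$.
\begin{proof}
Consider the stack of modifications $\calE\dashrightarrow\calE'$ at the untilt, together with a $\bB$-reduction of the fibre of $\calE$ there. The open substack where $\calE$ is trivial is $[G\bs(X\times\Gr)]$. The map to $\Bun_\bG$ given by $\calE'$ is a fibre bundle with fibre $I\bs\LG$ and structure group $\LpG$. On the fibre, $\tilde{\IC}_w[d]$ is the intersection complex of an $\LpG$-stable Schubert variety, which is suave and equivariantly self-dual. Hence $\tilde{\IC}_w$ is suave over $\Bun_\bG$, with relative dual $\tilde{\IC}_w[2d]$. Now tensor with the pullback of $\calA_\tau$, use Proposition \ref{prop:FS}(i), and push forward along $\pr_1$, which is proper on the support.
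\end{proof}
\end{corollary}

\subsection{A vanishing theorem}\label{sec:vanish}
In this subsection we work over a field $F$ which is the completed algebraic closure of a finitely generated valued extension of $E$. A complex of solid $F$-vector spaces is called \emph{countable} if each cohomology group is a direct sum of at most countably many copies of $F$. Countable complexes are stable under cones, direct summands and countable colimits. A \emph{perfectoid polydisc} is an inverse limit of polydiscs along $x\mapsto x^p$. All radii lie in $|F^\times|$.

Let $\bbA^d\subset X$ be a Weyl translate of the big cell, with its usual section $s:\bbA^d\to\bG$. Through $s$ we also regard $\bbA^d$ as a subspace of $\tilde X$. Let $U\subset\bbA^d$ be an open polydisc centered at $0$. Let $f\in F[x_1,\dots,x_d]$, and let $\calL_f=\calO e^f$ be the trivial line bundle with connection $\mathrm d+\mathrm df$. On any polydisc, $\calL_f$ is a summand of the pushforward of $1$ from the finite \'etale cover $y^{p^m}=\exp(p^mf)$, for $m$ large. We pull $\calL_f$ back to the spaces below through their first $d$ coordinates.

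\begin{lemma}\label{lem:ci}
Let $\bar\bbD$ be a closed perfectoid polydisc of dimension $e$, and let $\bbD$ be the open polydisc with the same radii. Let $Y\subset\bar\bbD$ be obtained by passing $c$ times in succession to the zero locus of a function. Then $R\Gamma_c(Y\cap\bbD,\calL_f)$ is countable and lies in degrees $\ge e-c$.
\begin{proof}
Functions on a Zariski closed subset of an affinoid perfectoid space extend to the whole space \cite[Remark 7.5]{BS22}. So $Y$ is the common zero locus of functions $g_1,\dots,g_c$ on $\bar\bbD$. By excision, $1_Y$ has a resolution whose term in degree $-j$ is the sum, over subsets $J$ of size $j$, of the extensions by zero from $\{\prod_{i\in J}g_i\neq0\}$. It is therefore enough to show that $R\Gamma_c(\bbD\cap\{g\ne0\},\calL_f)$ is countable and lies in degrees $\ge e$, for any function $g$ on $\bar\bbD$.

This open set is the increasing union of the sets $\bbD\cap\{|g|>\epsilon\}$. For fixed $\epsilon$, we may replace $g$ by a close approximation defined at a finite level of the tower. The set is then an inverse limit, along finite maps, of smooth Stein spaces $Y_m$ of dimension $e$. Its compactly supported cohomology is $\varinjlim_mR\Gamma_c(Y_m,\calL_f)$.

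A vector bundle on $Y_m$ has compactly supported coherent cohomology only in degree $e$ \cite{vdP92}. By (S2), $R\Gamma_c(Y_m,\calL_f)$ lies in degrees $\ge e$. Moreover $Y_m$ is the complement of finitely many rational subdomains in a closed polydisc. The overconvergent de Rham cohomology of a smooth affinoid is finite-dimensional \cite{Vez18}, so by excision the same holds for $R\Gamma_c(Y_m,\calL_f)$.
\end{proof}
\end{lemma}

For a vector bundle $\calV$ on the relative Fargues-Fontaine curve, let $\BC(\calV)$ be its Banach-Colmez space of sections.

\begin{lemma}\label{lem:BC}
Let $\bar\bbD$ and $\bbD$ be as above. Let $\calV\subset\calO(t)^a$ be a vector bundle on the curve over $\bar\bbD$, with $t\ge1$. Assume that the quotient is a successive extension of $ta$ copies of the structure sheaf of the untilt. Then $R\Gamma_c(\BC(\calV)|_\bbD,\calL_f)$ is countable and lies in degrees $\ge e$.
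\begin{proof}
Two sections of $\calO(1)$ without common zero give an exact sequence $0\to\calO^{t-1}\to\calO(1)^t\to\calO(t)\to0$. Hence $\BC(\calO(1))^{ta}\to\BC(\calO(t))^a$ is a torsor under $\Gamma=L^{(t-1)a}$. The space $\BC(\calO(1))$ is an open perfectoid disc \cite[\S II.2]{FS21}.

The preimage $Y$ of $\BC(\calV)|_\bbD$ thus lies in an open perfectoid polydisc of dimension $e+ta$, where it is defined by $ta$ successive equations. We exhaust this polydisc by smaller ones and apply Lemma \ref{lem:ci}. This shows that $R\Gamma_c(Y,\calL_f)$ is countable and lies in degrees $\ge e$. The complex in the statement is obtained by taking $\Gamma$-coinvariants. As $\Gamma$ is a countable union of compact open subgroups, it is a countable filtered colimit of direct summands of $R\Gamma_c(Y,\calL_f)$.
\end{proof}
\end{lemma}

For $\calP\in\sD$ and $\calA\in\Sh(\Bun_\bG)$, put $\Lambda(\calP,\calA)=R\Gamma_c(U,(\calP\star\calA)\ox\calL_f)$.

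\begin{proposition}\label{prop:Delta}
Let $b'$ be basic and let $\sigma$ be an irreducible supercuspidal representation of $G_{b'}$. For every $w$, the complex $\Lambda(\Delta_w,\calA_\sigma)$ is countable and lies in degrees $\ge d$.
\begin{proof}
Put $\ell=\ell(w)$. By base change,
\[
\Lambda(\Delta_w,\calA_\sigma)=R\Gamma_c(Y_w,\BL^*\calA_\sigma\ox\calL_f)[\ell],
\]
where $Y_w\subset U\times\Gr$ is the preimage of $[I^+\bs\Gr_w]$. A reduced expression for $w$ presents $Y_w\to U$ as a tower of $\bbA^1$-bundles. It also gives affine roots $(\alpha_j,n_j)$ of $I^+$, for $1\le j\le\ell$, whose root subgroups parametrize $\Gr_w$.

Let $\nu$ be the cocharacter with $\nu(\xi)\in\Gr_w$, and let $u_\alpha$ denote the root subgroups of $\bG$. Teichm\"uller lifts define a map
\[
\rho:\tilde Y=U_{\perf}\times\bbA^\ell_{\perf}\to Y_w,\qquad(x,a)\mapsto(x^\sharp,\gamma),\qquad\gamma=s([x])\prod_{j=1}^\ell u_{\alpha_j}([a_j]\xi^{n_j})\,\nu(\xi).
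\]
Each lift trivializes the next bundle in the tower. So $\rho$ is a composite of base changes of the proper map $\sharp:\bbA^1_{\perf}\to\bbA^1$. The sheaf $1$ is the summand of $\bbZ_p(1)$-invariants in $\sharp_*1$, and hence $1$ is a summand of $\rho_*1$. It is thus enough to show that $R\Gamma_c(\tilde Y,\BL^*\calA_\sigma\ox\calL_f)$ is countable and lies in degrees $\ge d+\ell$.

Let $\calE$ be the $\bG$-bundle over $\tilde Y$ defined by $\gamma$. We may assume that it lies in the component of $b'$. Choose an embedding $\bG\subset\SL_N$, and let $\calV$ be the vector bundle attached to $\calE$. Since $\bG$ is semisimple, the locus where $\calE$ is isomorphic to $\calE_{b'}$ is exactly the locus where $\calV$ is trivial. Trivializing the vector bundle attached to $\calE_{b'}$ embeds $G_{b'}$ in
\[
H=\{g\in\GL_N(L):\det g\in\calO_L^\times\}.
\]
The $H$-torsor induced by the $G_{b'}$-torsor of isomorphisms $\calE_{b'}\isom\calE$ is
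\[
W=\{v\in\BC(\calV^N):\det v\in\calO_L^\times\}.
\]
It is open and closed in $\BC(\calV^N)$, because $\det$ takes values in $\BC(\calO)=L$.

For a small compact open subgroup $J\subset H$, the supercuspidal representation $\sigma$ is a summand of $C_c(G_{b'}/(J\cap G_{b'}))$, hence of $C_c(H/J)$. Therefore our complex is a summand of $R\Gamma_c(W/J,\calL_f)$, and so of $R\Gamma_c(\BC(\calV^N),\calL_f)$.

Finally, $\gamma\in\LpG\cdot\nu(\xi)$ and $\det\gamma=1$. So for large $t$ we have $\calV\subset\calO(t)^N$, and the quotient is a direct sum of modules $B_{\dR}^+/\xi^i$ of total length $tN$. Exhaust $\tilde Y$ by polydiscs of dimension $d+\ell$ and apply Lemma \ref{lem:BC} to $\calV^N$.
\end{proof}
\end{proposition}

\begin{theorem}\label{thm:vanish}
For every $\calP\in\sP$, the complex $\Lambda(\calP,\calA_\tau)$ is countable and lies in degrees $\ge d$.
\begin{proof}
We extend scalars in $\sP$ to $C$. Every object of $\sD$ is a finite successive extension of shifts of the $\Delta_w$. By Propositions \ref{prop:FS} and \ref{prop:Delta}, the complexes $\Lambda(\calP,\calA_\tau)$ and $\Lambda(\calP,\calB_\delta)$ are countable and bounded below.

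We claim that there is a lower bound independent of $\calP\in\sP$. It suffices to consider simple $\calP$. By Corollary \ref{cor:quantum}(iii), (\ref{eq:assoc}) and (\ref{eq:spectral}), the complex $\Lambda(\calP,\calA_\tau)$ is then a summand of a direct sum of complexes $\Lambda(\IC_w,\calB_\delta)$ with $w\in\mathcal R$. There are only finitely many of these, which proves the claim.

Let $a$ be such a uniform lower bound. By Corollary \ref{cor:quantum}(ii), any $\calP$ fits in an exact sequence $0\to\calP\to\mathcal T\to\calP'\to0$ in $\sP$, where $\mathcal T$ is filtered by objects $\Delta_w$. The complex $\Lambda(\mathcal T,\calA_\tau)$ lies in degrees $\ge d$, and $\Lambda(\calP',\calA_\tau)$ lies in degrees $\ge a$. So $\min(d,a+1)$ is again a uniform lower bound. Repeating this, we reach $d$.
\end{proof}
\end{theorem}

\begin{corollary}\label{cor:vanish}
Let $\calF=\IC_w\star\tau$, and let $Z\subset\bbA^d$ be the closed unit polydisc. Then $H^i(Z,\calF\ox\calL_f)=0$ for $i>d$. For every $i$, any $F$-linear map from this solid vector space to a Banach space has image of at most countable dimension.
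\begin{proof}
Let $U$ be an open polydisc containing $Z$. A small compact open subgroup $K'\subset G$ preserves $U$, and the functions $\exp(f\circ g-f)$, for $g\in K'$, make $\calL_f$ equivariant. By Corollary \ref{cor:dual},
\[
R\Gamma([K'\bs U],\calF\ox\calL_f)\isom R\underline\Hom_F\big(R\Gamma_c(U,(\IC_w\star\tau^\vee)\ox\calL_{-f})^{K'},F\big)[-2d].
\]
By Theorem \ref{thm:vanish}, this complex lies in degrees $\le d$, and its cohomology groups are countable products of copies of $F$. A continuous map from such a product to a Banach space has finite rank. As $Z$ is compact, $R\Gamma(Z,\calF\ox\calL_f)$ is the colimit of these complexes along a shrinking sequence of pairs $(U,K')$. Both statements follow.
\end{proof}
\end{corollary}

\subsection{Global sections on the flag variety}
For an algebraic group $\mathbf H$, let $\mathbf H^\dagger$ be the overconvergent neighbourhood of the identity, so that $\mathbf H^{\dR}=\mathbf H/\mathbf H^\dagger$. The cohomology of $\mathbf H^\dagger$ is Lie algebra cohomology. For an open subgroup $K\subset G$, let $K^{\la}$ and $K^{\sm}=K^{\la}/\bG^\dagger$ be $K$ with its locally analytic and its locally constant functions. Sheaves on $[*/K^{\la}]$ are complexes of solid locally analytic representations \cite{RJRC23}. Pulling back along
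\[
\beta:[K^{\la}\bs X]\to[K^{\sm}\bs X^{\dR}]=[K\bs X]^{\dR}
\]
and taking coherent cohomology, we attach to $\calF\in\Sh([K\bs X])$ two such complexes:
\[
V(\calF)=R\Gamma(X,\calF_\calO),\qquad V^\omega(\calF)=R\Gamma(X,\calF_\calO\ox\omega_X)[d].
\]
We turn left modules into right modules by inversion when forming tensor products.

\begin{lemma}\label{lem:perfect}
Let $K$ be compact, and let $\calF\in\Sh([K\bs X])$ be suave with dual $\calF^\vee[2d]$. Let $A$ be a noetherian Banach $E$-algebra of finite global dimension, with a continuous homomorphism $D(K)\to A$. Put
\[
P=A\Lox_{D(K)}V(\calF),\qquad P'=V^\omega(\calF^\vee)\Lox_{D(K)}A.
\]
Then $P$ is a perfect complex of $A$-modules, and $R\Hom_A(P,A)\isom P'[-n]$.
\begin{proof}
The stack $[K^{\la}\bs\bG]=[K\bs\bG]^{\dR}$ is a cohomologically smooth cover of both the source and the target of $\beta$. So $\beta$ is cohomologically smooth. The stack $[*/K^{\la}]$ is cohomologically smooth with dualizing complex $E[n]$; this is Poincar\'e duality for locally analytic representations \cite{RJRC23,Hau26}. Comparing dualizing complexes gives $\beta^!1=\omega_X[n-d]$. Since $X$ is proper, $V=V(\calF)$ is suave on $[*/K^{\la}]$, with dual $V'[n]$, where $V'=V^\omega(\calF^\vee)$.

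Let $W$ be a complex of solid $A$-modules. Let $Q$ be the cone of the map of $(A,D(K))$-bimodules
\[
V'\ox_EW\to R\underline\Hom_E(V,W).
\]
By (\ref{eq:suave}), the derived locally analytic vectors of $Q$ for the right action vanish. As $A$ is a locally analytic representation of $K$, the projection formula \cite[Theorem A]{RJRC23} gives $R\Gamma(K,Q\ox_EA)=0$. By Poincar\'e duality this says $Q\Lox_{D(K)}A=0$. Now let $K$ act on $Q$ by conjugation. Poincar\'e duality and the cyclic invariance of Hochschild homology give
\[
R\Gamma(K,Q)[n]\isom\HH(D(K),Q)\isom\HH(A,Q\Lox_{D(K)}A)=0.
\]
Hence, naturally in $W$,
\[
R\underline\Hom_A(P,W)\isom R\Gamma(K,V'\ox_EW)\isom P'\Lox_AW[-n].
\]
So $P$ is a dualizable solid $A$-module, with dual $P'[-n]$.

It remains to see that a dualizable solid $A$-module $P$ is perfect. We argue as in the commutative case \cite{And21}. The object $P$ is compact, so it is a bounded complex of compact projective modules, which we may take to end in its top cohomological degree $j$. Its identity is homotopic to a chain map $t$ with trace class components. A trace class endomorphism is the sum of a topologically nilpotent one and one factoring through a finite free module. So the cokernel of $1-t$ in degree $j$ is finitely generated, and hence so is its quotient $H^j(P)$. Thus $H^j(P)$ is the quotient of a finite free module by a submodule generated by a compact set. As $A$ is noetherian, this submodule is finitely generated and closed. Therefore $H^j(P)$ is perfect. The truncation $\tau^{<j}P$ is then dualizable, and we conclude by induction.
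\end{proof}
\end{lemma}

The next lemma is a form of Beilinson-Bernstein localization. It holds over $E$ and over $F$. For $\calF\in\Sh(X)$, the complexes $V(\calF)$ and $V^\omega(\calF)$ are defined by the same formulas and carry an action of $\frg$.

\begin{lemma}\label{lem:pairing}
Let $\calF,\calG\in\Sh(X)$, and assume that one of them is supported on a compact subset of a big cell. Then
\[
V^\omega(\calG)\Lox_{U(\frg)}V(\calF)\isom\bigoplus_{i=0}^rR\Gamma(X,\calF\ox\calG)\ox\textstyle\bigwedge^i\frt\,[2d+i].
\]
\begin{proof}
Let $\calK$ be the pushforward of $\calO_X\boxtimes\omega_X$ along the cohomologically proper map $[\bG^\dagger\bs(X\times X)]\to(X\times X)^{\dR}$. By the projection formula, the left side is
\[
R\Gamma(X\times X,(\calF\boxtimes\calG)\ox\calK)[d+n].
\]
The sheaf $\calK$ is equivariant under $\bG^{\dR}$. By Shapiro's lemma, its fibre at a rational point $(x,y)$ is
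\[
R\Gamma(\frg,\calO_{X,x}\ox\omega_{X,y})=R\Gamma(\frb_x,\omega_{X,y}).
\]
Here $\omega_{X,y}$ is the space of germs, and $\frb_x$ is the stabilizer of $x$.

Choose a maximal torus fixing $x$ and $y$. Let $H$ be the sum of the coroots of $\frb_y$, and let $m$ be the sum of the values of the roots of $\frb_y$ on $H$. The space $\omega_{X,y}$ has a topological basis of monomials. Their $H$-weights are integers $\ge m$, with equality only for the monomial of degree $0$. The $H$-weights on $\bigwedge^\bullet\frb_x^*$ are integers $\ge-m$. Equality occurs only when $x=y$, and then exactly on $\bigwedge^d\frn_x^*\ox\bigwedge^\bullet\frt^*$.

The action of $H$ on the Chevalley-Eilenberg complex is homotopic to zero. It is invertible on the part of positive weight, because dividing the coefficients of a germ by integers of linear growth gives again a germ. So the fibre of $\calK$ vanishes for $x\ne y$, and equals $\bigoplus_i\bigwedge^i\frt^*[-d-i]$ for $x=y$.

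By equivariance and excision, $\calK$ is supported on the diagonal. It is constant over a big cell, on which a unipotent subgroup acts simply transitively. The formula follows from $n=2d+r$.
\end{proof}
\end{lemma}

\subsection{Holonomicity and exactness}\label{sec:exact}
Let $K=\bG(\calO_L)$. For $h\ge1$ put $K_h=\exp(p^{h+2}\frg_{\calO_L})$, and let $\hat U_h$ be the $p$-adic completion of $U(p^h\frg_{\calO_E})$ with $p$ inverted. The exponential gives a homomorphism $D(K_h)\to\hat U_h$. Put $D_h=\hat U_h\rtimes_{K_h}K$.

Let $Z$ be the closed unit polydisc in a Weyl translate of the big cell, with integral coordinates $x_1,\dots,x_d$. These polydiscs cover $X$. Put $\zeta_i=p^h\partial/\partial x_i$, and let $A=A_{Z,h}=E\langle x,\zeta\rangle$ be the affinoid Weyl algebra. The action of $\frg$ on $X$ gives a map $\hat U_h\to A$.

The unit ball of $A$ reduces to $k[x,\zeta]$ modulo $\varpi$. For a finitely generated $A$-module $H$, let $\bar H$ be the reduction of a finitely generated lattice, and let $\dim H$ be the dimension of its support in $\bbA^{2d}_k$. We call $H$ \emph{holonomic} if $\dim H\le d$. We use the following known facts.
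\begin{enumerate}[(D1)]
\item The algebras $D_h$ give a Fr\'echet-Stein presentation of $D(K)$ \cite[\S6.5]{Ard21}. The algebras $\hat U_h$ and $A$ are noetherian of finite global dimension, and $\hat U_h$ is flat over $U(\frg)$.
\item If $H\neq0$, then $\dim H\ge d$, and $\Ext^j_A(H,A)=0$ for $j<2d-\dim H$ \cite[Theorem B and \S3.3]{AW13}. The same holds for right modules.
\item Let $\mathfrak m$ be the augmentation ideal of the center of $U(\frg)$. On finitely generated $\hat U_h/\mathfrak m$-modules, the functors $A_{Z,h}\ox-$ are exact, and they are jointly faithful as $Z$ varies. This is the localization theorem of \cite{AW13}; see \cite{HPSS19,Ard21} for arbitrary $p$.
\end{enumerate}

\begin{lemma}\label{lem:Lagrangian}
Let $Y\subset\bbA^{2d}_k$ be irreducible and closed of dimension $\ge d$. There is a symmetric matrix $Q$ over $k$ such that $\zeta-Qx:Y\to\bbA^d$ is dominant.
\begin{proof}
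Let $Y_\infty\subset\bbP^{2d-1}$ be the part at infinity of the closure of $Y$. The symplectic group acts transitively on $\bbP^{2d-1}$. By Kleiman's theorem, a general Lagrangian subspace $\Lambda$ satisfies $\dim(\bbP\Lambda\cap Y_\infty)\le\dim Y-d-1$. A general $\Lambda$ is the graph of a symmetric matrix $Q$. The fibres of $\zeta-Qx$ on $Y$ then have dimension at most $\dim Y-d$, so the map is dominant.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop:holonomic}
Let $\calF=\IC_w\star\tau$ and $\calF^\vee=\IC_w\star\tau^\vee$. Let $P$ and $P'$ be the complexes of Lemma \ref{lem:perfect} for $D(K_h)\to A$. Their cohomology modules are holonomic, and $P$ lies in degrees $[-r,0]$.
\begin{proof}
\emph{Step 1: test modules.} Fix a symmetric matrix $Q$ over $\calO_E$ and put $\eta=\zeta-Qx$. The $\eta_i$ commute, and $[\eta_i,x_j]=p^h\delta_{ij}$. For $\rho\ge1$, let $A_\rho$ be the completion of the Weyl algebra for the norm with $|x_i|=\rho$ and $|\eta_i|=1$. Thus $A_1=A$.

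Fix $\rho>1$ so close to $1$ that $p^h\frg_{\calO_E}$ has norm at most $|p|^{-1/2}$ in $A_\rho$. Then $D(K_h)\to A$ factors through $A_\rho$. After a finite extension of $E$, we may take $\rho\in|E^\times|$. If we view the $\eta_i$ as coordinates and the $x_i$ as derivations, then $A_\rho\to A$ is a transition map between completed rings of differential operators on a polydisc. It is therefore flat \cite[\S6]{AW19}.

Let $F$ be the completed algebraic closure of $E(c_1,\dots,c_d)$ with the Gauss norm, and put
\[
f=-p^{-h}\Big(\tfrac12\,{}^txQx+\sum_ic_ix_i\Big).
\]
Let $N_\rho$ and $N_1$ be the sections of $\omega_X\ox\calL_f$ on the closed polydiscs over $F$ of radius $\rho$ and $1$. Let $N^\dagger$ be the overconvergent sections on $Z_F$. Then $N_\rho$ and $N_1$ are right modules over $A_\rho$ and $A$, on which $\eta_i$ acts as $c_i-p^h\partial/\partial x_i$. We have $K_h$-equivariant maps $N_\rho\to N^\dagger\to N_1$.

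Modulo $\varpi$, the unit ball of $N_1$ is $(\calO_F/\varpi)\ox_{k[\eta]}k[x,\eta]$. This is flat over $k[x,\eta]$, because $\calO_F/\varpi$ is an algebra over the field $k(\eta)$. Being complete and torsion free, the unit ball of $N_1$ is flat over that of $A$. In the same way $N_\rho$ is flat over $A_\rho$. It also follows that, for finitely generated $H$, the space $N_1\ox_AH$ is an $F$-Banach space with an orthonormal basis of cardinality
\begin{align}\label{eq:rank}
\dim_{k(\eta)}k(\eta)\ox_{k[\eta]}\bar H.
\end{align}

\emph{Step 2: the test spaces are finite-dimensional.} Put $V=V(\calF)$ and $P_\rho=A_\rho\Lox_{D(K_h)}V$. This complex is perfect by Corollary \ref{cor:dual} and Lemma \ref{lem:perfect}. By flatness we obtain maps
\begin{align}\label{eq:test}
N_\rho\ox_{A_\rho}H^i(P_\rho)\to H^i(N^\dagger\Lox_{D(K_h)}V)\to N_1\ox_AH^i(P).
\end{align}
The composite has dense image, since $H^i(P)=A\ox_{A_\rho}H^i(P_\rho)$ and $N_\rho$ is dense in $N_1$.

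The middle term is the space of $K_h$-coinvariants of the smooth representation $H^i(N^\dagger\Lox_{U(\frg)}V)$. We have $N^\dagger=V^\omega(\calG)[-d]$, where $\calG$ is the pushforward of $\calL_f|_{Z_F}$. So Lemma \ref{lem:pairing} gives
\[
H^i(N^\dagger\Lox_{U(\frg)}V)\isom\bigoplus_{j=0}^rH^{i+d+j}(Z_F,\calF\ox\calL_f)\ox\textstyle\bigwedge^j\frt.
\]
By Corollary \ref{cor:vanish}, the composite (\ref{eq:test}) is zero for $i>0$, and its image always has at most countable dimension. Its source is a Banach space, so by Baire's theorem it has finite rank. Hence $N_1\ox_AH^i(P)$ is finite-dimensional for all $i$, and zero for $i>0$.

\emph{Step 3: supports.} We have shown that, for every $Q$, the number (\ref{eq:rank}) for $H=H^i(P)$ is finite, and is zero for $i>0$. By Lemma \ref{lem:Lagrangian}, a component of the support of $\bar H$ of dimension $\ge d$ makes this number non-zero for some $Q$. A component of dimension $>d$ makes it infinite. So every $H^i(P)$ is holonomic. For $i>0$ it has dimension $<d$, and it vanishes by (D2).

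\emph{Step 4: duality.} We repeat Steps 1--3 for the complex of right modules $P'$, using sections of $\calL_{-f}$ as left test modules. The overconvergent sections are now $V(\calG)$, with $\calG$ the pushforward of $\calL_{-f}|_{Z_F}$. So the groups which occur in degree $i$ are $H^{i+2d+j}(Z_F,\calF^\vee\ox\calL_{-f})$. We find that $P'$ has holonomic cohomology and lies in degrees $\le-d$.

By Lemma \ref{lem:perfect}, $R\Hom_A(P,A)$ has holonomic cohomology and lies in degrees $\le n-d=d+r$. Dualizing once more and using (D2), we see that $P$ lies in degrees $\ge-r$.
\end{proof}
\end{proposition}

\begin{corollary}\label{cor:degree0}
Let $\calF=\IC_w\star\tau$. Then $M_h=D_h\Lox_{D(K)}V(\calF)$ is a finitely generated $D_h$-module in degree $0$, killed by $\mathfrak m^{n+1}$.
\begin{proof}
As a complex of $\hat U_h$-modules, $M_h=\hat U_h\Lox_{D(K_h)}V(\calF)$. It is perfect by Lemma \ref{lem:perfect}. An element of $\mathfrak m$ defines the zero differential operator on $X$, so it acts by zero on the underlying complex of $V(\calF)$. The complex $M_h$ is a summand of the Chevalley-Eilenberg complex of $\hat U_h\ox V(\calF)$, which has $n+1$ terms. So $\mathfrak m^{n+1}$ kills its cohomology.

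Let $H\ne0$ be a finitely generated $\hat U_h$-module killed by a power of $\mathfrak m$. The ideal $\mathfrak m$ is generated by a regular sequence of length $r$. By (D3), $\Tor_j^{\hat U_h}(A,H)$ is obtained by applying $A\ox_{\hat U_h/\mathfrak m}-$ to the Koszul homology of $H$. It vanishes for $j>r$. Since $H/\mathfrak mH$ and $H[\mathfrak m]$ are non-zero, each of $\Tor_0$ and $\Tor_r$ is non-zero for some $Z$.

Suppose $M_h\neq0$, and let $i_-$ and $i_+$ be its lowest and highest degrees. Then $P=A\Lox_{\hat U_h}M_h$ has non-zero cohomology in degree $i_+$ for some $Z$, and in degree $i_--r$ for some $Z$. Proposition \ref{prop:holonomic} gives $i_+\le0$ and $i_-\ge0$.
\end{proof}
\end{corollary}

A general $\calP\in\sP$ is not $I$-equivariant, so $\calP\star\tau$ lives only on $[G\bs\tilde X]$. We extend the functor $V$ to such sheaves. Let $\Log$ be the sheaf on $[\tilde X/\bT^\dagger]$ attached to the representation $\Sym\frt^*$ of $\bT^\dagger$ by translations. The map $q:[\tilde X/\bT^\dagger]\to X$ is a $\bT^{\dR}$-torsor, and on its fibres $\Log$ is the connection $\calO[\log t_1,\dots,\log t_r]$. The compactly supported cohomology of this connection is the line $H^r_c(\bT)$, placed in degree $r$. Hence $q_!\Log[r]\isom\calO_X$. For $\calF\in\Sh([G\bs\tilde X])$, put
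\begin{align}\label{eq:Vlog}
V(\calF)=R\Gamma_c([\tilde X/\bT^\dagger],\calF\ox\Log)[r],
\end{align}
where $\calF$ is pulled back along $[\tilde X/\bT^\dagger]\to\tilde X^{\dR}$. By the projection formula, this agrees with the earlier definition when $\calF$ comes from $[G\bs X]$.

For $\calP\in\sP_b$, we can now define
\[
M_\tau(\calP)=R\varprojlim_h\big(D_h\Lox_{D(K)}V(\calP\star\tau)\big).
\]
This completion is unchanged if $K$ is replaced by another compact open subgroup. So the action of $G$ on $V(\calP\star\tau)$ extends to it by transport of structure.

\begin{theorem}\label{thm:main}
The complex $M_\tau(\calP)$ is a coadmissible $D(G)$-module in degree $0$, and the functor $M_\tau$ is exact. The module $M_\tau(\calP)$ is killed by a power of $\mathfrak m$, and all its localizations $A_{Z,h}\ox_{D(K_h)}M_\tau(\calP)$ are holonomic.
\begin{proof}
The functor $\calP\mapsto D_h\Lox_{D(K)}V(\calP\star\tau)$ is triangulated. By Corollary \ref{cor:degree0}, it sends simple perverse sheaves to finitely generated modules in degree $0$. It is therefore an exact functor from $\sP_b$ to finitely generated $D_h$-modules. These modules are compatible with base change along $D_{h+1}\to D_h$. By \cite[\S3]{ST03}, their limit is coadmissible, the higher limits vanish, and $M_\tau$ is exact. The last two assertions follow from Corollary \ref{cor:degree0} and Proposition \ref{prop:holonomic} by induction on the length of $\calP$.
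\end{proof}
\end{theorem}

\begin{corollary}\label{cor:smooth}
The complex $T_\lambda\tau$ lies in degree $0$, and $M_\tau(\calS_\lambda)\isom\hat{T_\lambda\tau}$. If $\calS_\lambda\in\sP_b$, then $T_\lambda\tau\neq0$.
\begin{proof}
Since $R\Gamma(X,\calO_X)=E$, we have $V(\calS_\lambda\star\tau)=T_\lambda\tau$. This is a complex of admissible smooth representations by (\ref{eq:spectral}). By the flatness in (D1),
\begin{align}\label{eq:coinv}
D_h\Lox_{U(\frg)}E=E[K/K_h]=E\Lox_{U(\frg)}D_h.
\end{align}
So $D_h\Lox_{D(K)}\sigma=\sigma_{K_h}$ for a smooth representation $\sigma$. If $\sigma$ is admissible, then $\varprojlim_h\sigma_{K_h}=\hat\sigma$. The first two claims now follow from Theorem \ref{thm:main}.

The trivial representation is a summand of $r_\lambda^\vee\ox r_\lambda$, so $T_\lambda\calA_\tau\neq0$. By Proposition \ref{prop:FS} this sheaf is supported on basic strata. If $\calS_\lambda\in\sP_b$, it lives on the component of the trivial bundle, where the trivial bundle is the only basic point. Hence $T_\lambda\tau\neq0$.
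\end{proof}
\end{corollary}

\section{Applications to locally analytic $\Ext^1$-groups}

\subsection{Lie algebra cohomology}
We first express the Lie algebra cohomology of $M_\tau(\calP)$ in terms of the affine Grassmannian. The perverse sheaves ${}^pH^i\Av\calP$ are $\LpG$-equivariant, so they are direct sums of Satake sheaves.

\begin{theorem}\label{thm:Lie}
For $\calP\in\sP_b$ and all $i$, there is a $G$-equivariant isomorphism
\[
H^i(\frg,M_\tau(\calP))\isom M_\tau({}^pH^i\Av\calP).
\]
\begin{proof}
Put $V=V(\calP\star\tau)$. The map $[\bG^\dagger\bs\tilde X/\bT^\dagger]\to\tilde X^{\dR}$ is a gerbe with group $\bB^\dagger$. The weights of $H^j(\frn,E)$ are non-zero for $j>0$, so
\[
R\Gamma(\frb,\Sym\frt^*)=R\Gamma(\frt,\Sym\frt^*)=E.
\]
Thus the pushforward of $\Log$ along the gerbe is $1$. From (\ref{eq:Vlog}), the projection formula and (\ref{eq:Av}), we get
\[
R\Gamma(\frg,V)\isom R\Gamma_c(\tilde X,\calP\star\tau)[r]\isom R\Gamma_c(\Gr,\Av\calP\ox\BL^*\calA_\tau).
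\]
Filter the equivariant complex $\Av\calP$ by its perverse truncations. By Corollary \ref{cor:smooth}, the $i$th graded piece contributes only to degree $i$. So $H^i(\frg,V)$ is an admissible smooth representation, and $\hat{H^i(\frg,V)}=M_\tau({}^pH^i\Av\calP)$.

On the other hand, (\ref{eq:coinv}) and Poincar\'e duality give
\[
R\Gamma(\frg,D_h\Lox_{D(K)}V)\isom E[K/K_h]\Lox_{D(K)}V[-n]\isom R\Gamma(\frg,V)_{K_h}.
\]
These complexes have finite-dimensional cohomology, so we may pass to the limit over $h$. We find that the $G$-equivariant map $V\to M_\tau(\calP)$ identifies $H^i(\frg,M_\tau(\calP))$ with $\hat{H^i(\frg,V)}$.
\end{proof}
\end{theorem}

\begin{corollary}\label{cor:faithful}
The functor $M_\tau$ is faithful.
\begin{proof}
As $M_\tau$ is exact, it suffices to show that $M_\tau(\IC_w)\ne0$. Up to a shift, the hypercohomology of $\Av\IC_w$ is $H_c^*(\bG)\ox H^*(\Gr,\IC_w)$, which is non-zero. So some ${}^pH^i\Av\IC_w$ is non-zero. By Theorem \ref{thm:Lie} and Corollary \ref{cor:smooth}, $H^i(\frg,M_\tau(\IC_w))\ne0$.
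\end{proof}
\end{corollary}

\begin{lemma}\label{lem:Av}
Let $\calP\in\sP$ and $i\in\bbZ$. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item ${}^pH^j\Av\calP=0$ for all $j<i$;
\item $\Ext^j_\sD(\calS_\lambda,\calP)=0$ for all $\lambda$ and all $j<i$.
\end{enumerate}
If they hold, then ${}^pH^i\Av\calP\isom\bigoplus_\lambda\Ext^i_\sD(\calS_\lambda,\calP)\ox\calS_\lambda$.
\begin{proof}
These are statements about multiplicities, so by Proposition \ref{prop:compare} we may work on the complex affine Grassmannian. There $\tilde\calP$ is locally constant along the orbits of $\bT(\bbC)\isom(S^1)^r\times\mathbb R^r$ on $\tilde X$, and $X$ is compact. Hence $\Av\calP\isom\pr_{2*}\tilde\calP$. So $\Av$ is right adjoint to the functor forgetting $\LpG$-equivariance. Equivariant perverse sheaves form a semisimple category with simple objects $\calS_\lambda$. The lemma follows by considering the lowest non-zero perverse cohomology sheaf of $\Av\calP$.
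\end{proof}
\end{lemma}

\subsection{Calculation of the extension groups}
We can now transfer extension groups from the quantum group to $D(G)$.

\begin{proposition}\label{prop:Ext}
Let $\calP\in\sP_b$ and $i$ satisfy the conditions of Lemma \ref{lem:Av}, and let $\pi$ be an admissible smooth representation of $G$. Then $\Ext^j_{D(G)}(\hat\pi,M_\tau(\calP))=0$ for $j<i$, and
\[
\Ext^i_{D(G)}(\hat\pi,M_\tau(\calP))\isom\bigoplus_\lambda\Ext^i_\sD(\calS_\lambda,\calP)\ox\Hom_G(\pi,T_\lambda\tau).
\]
\begin{proof}
The Chevalley-Eilenberg complex $D(G)\ox\bigwedge^\bullet\frg$ is a free resolution of the smooth distribution algebra $D^\infty(G)$ \cite[\S3]{ST05}. This gives a spectral sequence
\[
\Ext^a_{D^\infty(G)}(\hat\pi,H^j(\frg,M_\tau(\calP)))\Rightarrow\Ext^{a+j}_{D(G)}(\hat\pi,M_\tau(\calP)).
\]
By Theorem \ref{thm:Lie}, the rows $j<i$ vanish. So the abutment vanishes in degrees $<i$, and in degree $i$ it is $\Hom_{D(G)}(\hat\pi,M_\tau({}^pH^i\Av\calP))$. We conclude by Lemma \ref{lem:Av} and Corollary \ref{cor:smooth}, since $\Hom_{D(G)}(\hat\pi,\hat\sigma)=\Hom_G(\pi,\sigma)$ for admissible smooth $\sigma$.
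\end{proof}
\end{proposition}

For example, the proposition applies with $i=1$ to every simple object $\IC_w$ which is not a Satake sheaf. The dimensions of the spaces $\Ext^1_\sD(\calS_\lambda,\IC_w)$ are then leading coefficients of affine Kazhdan-Lusztig polynomials.

Let $\mu\ne0$ be a dominant cocharacter with $\calS_\mu\in\sP_b$. Assume that $d_\mu\ge2$ or that $\mu$ is minuscule. This is the condition in the introduction, because $d_\mu=1$ exactly when $\mu$ is supported on one factor of type $A_1$. Define
\[
\tilde M_\mu=M_\tau(\Delta_{\mu^+}),\qquad M_{c,\mu}=M_\tau(\ker(\Delta_{\mu^+}\to\calS_\mu)).
\]
Theorem \ref{thm:main} and Corollary \ref{cor:smooth} give the exact sequence (\ref{eq:introseq}).

\begin{theorem}\label{thm:Ext1}
For every admissible smooth representation $\pi$ of $G$, pullback of the extension (\ref{eq:introseq}) is an isomorphism
\[
\Hom_G(\pi,T_\mu\tau)\aisom\Ext^1_{D(G)}(\hat\pi,M_{c,\mu}).
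\]
In particular, if $\pi$ is irreducible, every non-split extension of $\hat\pi$ by $M_{c,\mu}$ embeds in $\tilde M_\mu$.
\begin{proof}
We show that ${}^pH^j\Av\Delta_{\mu^+}=0$ for $j\le1$. By Proposition \ref{prop:compare} we may work over $\bbC$. There are a Weyl group element $v$ and a subgroup $\bN_v\subset\bN$ of dimension $d_\mu$ such that
\[
\bN_v\times\Gr_{\mu^-}\aisom\Gr_{\mu^+},\qquad(u,y)\mapsto u\dot vy.
\]
Up to a fixed shift, $\Av\calP$ is the $!$-pushforward of $1\boxtimes\calP$ along the action map of a finite-dimensional quotient of $\LpG$. For $\calP=\Delta_{\mu^+}$, we absorb $u\dot v$ into the group variable and integrate over the affine space $\bN_v$. This gives
\[
\Av\Delta_{\mu^+}\isom\Av\Delta_{\mu^-}[-d_\mu].
\]
The sheaf $\Delta_{\mu^-}$ is perverse, so $\Av\Delta_{\mu^-}$ lies in perverse degrees $\ge0$ by Lemma \ref{lem:Av}. This proves the claim when $d_\mu\ge2$. If $\mu$ is minuscule, then $\Gr_{\mu^-}$ is a point. So $\Delta_{\mu^-}$ is simple and is not a Satake sheaf. Then $\Av\Delta_{\mu^-}$ lies in degrees $\ge1$, and the claim follows from $d_\mu\ge1$.

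By Proposition \ref{prop:Ext}, both $\Hom_{D(G)}(\hat\pi,\tilde M_\mu)$ and $\Ext^1_{D(G)}(\hat\pi,\tilde M_\mu)$ vanish. So the connecting map of (\ref{eq:introseq}) is an isomorphism. If $\pi$ is irreducible, a non-zero map $\hat\pi\to\hat{T_\mu\tau}$ is injective, and the pullback along it is a submodule of $\tilde M_\mu$.
\end{proof}
\end{theorem}

\begin{remark}\label{rmk:PGL2}
Let $\bG=\PGL_2$ and let $\mu$ be minuscule, so that $\tau$ is a representation of the quaternion group. Then $M_{c,\mu}=M_\tau(\Delta_{\mu^-})$. The sheaf $\Delta_{\mu^-}\star\tau$ is the extension by zero of the local system attached to $\tau$ on the Drinfeld upper half plane $\Omega$. By the proof of Lemma \ref{lem:perfect} and \cite[Theorem C]{RJRC23}, the strong dual of $M_{c,\mu}$ is
\[
V^\omega(\Delta_{\mu^-}\star\tau^\vee)=H^1_c(\Omega,\tau^\vee\ox\omega_\Omega).
\]
By Serre duality, $M_{c,\mu}$ is the $\tau^\vee$-part of the functions on the Drinfeld tower. By \cite{Su25}, the $\tau^\vee$-part of the differential forms is a universal extension, so it is isomorphic to $\tilde M_\mu$.
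\end{remark}

It remains to express the answer in terms of the parameter $\varphi$. For an admissible smooth representation $\pi$, put
\[
\delta_{\pi,\tau}=\bigoplus_\delta\delta\ox\Hom_G(\pi,H^0(\calB_\delta|_{[*/G]}))^*,
\]
with $\calB_\delta$ as in Proposition \ref{prop:FS}. This is a finite-dimensional representation of $S_\varphi$, and it does not depend on $\mu$.

\begin{corollary}\label{cor:param}
There is an isomorphism
\[
\Ext^1_{D(G)}(\hat\pi,M_{c,\mu})\isom\Hom_{S_\varphi}(\delta_{\pi,\tau},r_\mu\circ\varphi).
\]
If $\bG=\PGL_m$ and $\pi$ is the Jacquet-Langlands transfer of $\tau$, the right side is the tensor product of $r_\mu\circ\varphi$ with a line.
\begin{proof}
The first statement follows from Theorem \ref{thm:Ext1} and (\ref{eq:spectral}).

For $\PGL_m$, the group $S_\varphi$ is the center of $\SL_m$, which acts on $r_\mu$ by a character. So it is enough to show that $\Hom_G(\pi,T_\mu\tau)$ has dimension $\dim r_\mu$. By the proof of Proposition \ref{prop:FS}, this space is the realization of a dualizable motive over $k$. The realization lies in degree $0$ by Corollary \ref{cor:smooth}. Its dimension is therefore the categorical dimension of the motive, which is also the Euler characteristic of the $\ell$-adic realization. This Euler characteristic is $\dim r_\mu$, by the Kottwitz conjecture for inner forms of general linear groups \cite{HKW22}.
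\end{proof}
\end{corollary}

\end{document}
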